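\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\inv}{^{-1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
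\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cone}{cone}

\title{Classifiable crossed products by a prescribed amenable group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which classifiable C*-algebras are crossed products $C(X)\rtimes G$ by a countable group $G$ that is given in advance. For every torsion-free amenable group $G$ containing $\Z^3$, we construct free minimal actions on one-dimensional continua that realise any $K$-theory, trace simplex and pairing, up to a direct summand coming from $C^*(G)$. We then prove a converse: this summand is unavoidable whenever the unit generates a direct summand of $K_0$. This determines the range of the invariant in that case. Finally, with no hypothesis on the countable group $G$, we show that the Jiang--Su algebra is a crossed product $C(X)\rtimes_{\mathrm r}G$ if and only if $G$ is nontrivial and amenable and $C^*(G)$ has the $K$-theory of $\C$.
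\end{abstract}

\maketitle

\section{Introduction}

Crossed products go back to the group measure space construction of Murray and von Neumann. In the topological version, a countably infinite amenable group $G$ acts on a compact metrizable space $X$, and one asks that
\begin{center}
(1)~every stabiliser is trivial, and \qquad (2)~every orbit is dense.
\end{center}
The crossed product $C(X)\rtimes G$ of such a free minimal action is simple, nuclear and stably finite. When $X$ is finite-dimensional, it is moreover \emph{classifiable}, so that it is determined by its $K$-theory and traces. It is natural to ask which classifiable C*-algebras one obtains in this way.

If the action may be replaced by a twisted groupoid, the answer is known. Renault \cite{Ren} identified Cartan pairs with twists over effective \'etale groupoids, and X.~Li \cite{Li} constructed such a model for every classifiable C*-algebra. This was one motivation for Duwenig and B.~Li \cite{DL} to study how twisted groupoid C*-algebras decompose as C*-blends, the crossed product being the basic example of a blend \cite{Exe13}. Ivanov and Raad \cite{IR} and Evington and Sibbel \cite{ES} have since removed the twist. In all of these constructions, the groupoid is built to fit the algebra.

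Much less is known when the acting group is prescribed, a question raised in the problem list \cite{STW}. For $G=\Z$, large classes of invariants were realised in \cite{GPS,DPS18,DPS23}. For other groups, the test case is the Jiang--Su algebra $\cZ$. Ma and Wu \cite[Theorem C]{MW} proved that $\cZ\cong C(X)\rtimes_{\mathrm r}G$ forces $G$ to be amenable, torsion-free and rationally acyclic, and Curda, Hua and Slutsky \cite{CHS} have recently used acyclic groups to control the $K$-theory of crossed products. Our goal is a realisation theorem that applies to an arbitrary torsion-free amenable group, together with a matching obstruction.

We now describe the results and the steps that lead to them. If $X$ is a one-dimensional continuum, then the Baum--Connes isomorphism expresses $K_*(C(X)\rtimes G)$ through $K_*(C^*(G))$ and the homology groups $H_p(G;H^1(X))$. We therefore have to prescribe these groups while keeping the action minimal and keeping track of its invariant measures.

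In Section~\ref{sec:base}, we construct a connected free minimal $G$-space which has a given simplex of invariant measures and whose cohomology is invisible in low degrees (Theorem~\ref{thm:base}). The method of writing patterns on tiles is familiar from symbolic dynamics \cite{Dow,FH,FT}. The new point is to carry it out with set-valued local rules whose values have no cohomology in degrees $0$ and $1$.

In Section~\ref{sec:curve}, we lower the dimension to one by blowing up null sets (Proposition~\ref{prop:thin}). Blow-ups were used by Deeley, Putnam and Strung \cite{DPS18} to remove the cohomology of a sphere. Here the translates of the set being blown up may intersect freely: since $G$ is torsion-free, the cohomology created in this way is induced from the trivial subgroup.

In Section~\ref{sec:torus}, we add and remove homology classes by means of torus extensions. We show that a generic perturbation of such an extension creates no new invariant measures (Proposition~\ref{prop:generic}). The category argument follows \cite{AK,GW}, and the required density is proved by a random choice.

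In Section~\ref{sec:main}, we turn to C*-algebras. Suppose $G$ is torsion-free, amenable and contains $\Z^3$, and let $A$ be unital, stably finite and classifiable. We prove that $A$ is the crossed product of a free minimal action of $G$ whenever there is a homomorphism $K_*(C^*(G))\to K_*(A)$ which
\begin{center}
(a)~is split injective, and \qquad (b)~preserves the unit and the trace.
\end{center}
Conversely, such a homomorphism must exist if $[1_A]$ generates a direct summand of $K_0(A)$ (Theorems~\ref{thm:realise} and~\ref{thm:range}). The subgroup $\Z^3$ is needed only to impose relations in $K_0$. We can therefore settle the test case for all countable groups: $\cZ$ is a crossed product by $G$ if and only if $G$ is nontrivial and amenable, $K_0(C^*(G))=\Z[1]$ and $K_1(C^*(G))=0$ (Theorem~\ref{thm:Z}). If such a group contains $\Z^3$, which is automatic when it is elementary amenable, then its actions produce every unital stably finite classifiable C*-algebra.

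\section{Preliminaries}

\subsection{Actions and crossed products}

Except in Theorem~\ref{thm:Z}, $G$ denotes a nontrivial countable torsion-free amenable group. A finite set $S\subseteq G$ is \emph{sufficiently invariant} if $|Sg\mathbin{\triangle}S|/|S|$ is small enough for $g$ in a large enough finite set. We write $\T=\R/\Z$ additively and put $\e(s)=\exp(2\pi is)$. Cohomology of spaces is \v Cech cohomology with integer coefficients. A \emph{curve} is a compact connected metrizable space of covering dimension one.

All $G$-spaces are nonempty, compact and metrizable, and $G$ acts on functions by $(g\cdot f)(x)=f(g\inv x)$. We let $\cM(X)$ be the simplex of invariant probability measures, and we call a set \emph{null} if it is null for all of them. By amenability, an equivariant surjection $X'\to X$ maps $\cM(X')$ onto $\cM(X)$. We call it a \emph{strict extension} if this map is bijective. Amenability also shows that $X$ is minimal if all of its invariant measures have full support.

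A unital C*-algebra is \emph{classifiable} if it is simple, separable, nuclear and $\cZ$-stable and satisfies the UCT. Such algebras are classified by the invariant $(K_0,[1],K_1,T,\rho)$, where $T$ is the simplex of tracial states and $\rho\colon K_0\to\Aff(T)$ is the pairing; see \cite{CGSTW} and \cite[Section 1]{STW}.

If $X$ is a free minimal $G$-space, then the tracial states of $C(X)\rtimes G$ are the compositions $\tau_\mu$ of the measures $\mu\in\cM(X)$ with the canonical expectation. If $X$ is also finite-dimensional, then $C(X)\rtimes G$ is classifiable. Here the UCT is due to Tu \cite{Tu}, and $\cZ$-stability is due to Kerr and Naryshkin \cite{KN} for elementary amenable groups and to Glasner and Liu \cite{GL} in general. We use the preprint \cite{GL} for nothing else.

By the Baum--Connes isomorphism \cite{HK} and the $L^2$-index theorem, the canonical trace takes integer values on $K_0(C^*(G))$. We denote its kernel by $\widetilde K_0(C^*(G))$, so that
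\[
K_0(C^*(G))=\Z[1]\oplus\widetilde K_0(C^*(G)).
\]

\subsection{Small boundaries}

A $G$-space has \emph{small boundaries} if its topology has a base of open sets with null boundary. We will use the following consequence of the compactness of $\cM(X)$ without comment: if $U$ is open and $\mu(U)>c$ for all $\mu\in\cM(X)$, then the same is true of some compact subset of $U$.

\begin{lemma}\label{lem:sbp}
For a $G$-space $X$, the following are equivalent.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} $X$ has small boundaries.
\item\label{S2} The functions with null zero set are dense in $C(X,\R)$.
\item\label{S3} For each $\epsilon>0$, the functions $f$ with $\mu(f=0)<\epsilon$ for all $\mu\in\cM(X)$ are dense in $C(X,\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets of functions in \ref{S3} are open, so \ref{S2} and \ref{S3} are equivalent by Baire's theorem. Given \ref{S2}, sets of the form $\{f>0\}$ yield \ref{S1}. Given \ref{S1}, $f\in C(X,\R)$ and $\delta>0$, choose an open set $O$ with null boundary such that $\{f\geq\delta\}\subseteq O\subseteq\{f>0\}$. Choose a continuous $k\colon X\to[-\delta,\delta]$ which is positive on $O$ and negative off $\overline O$. Then $\max(f-\delta,0)+\min(f+\delta,0)+k$ is within $2\delta$ of $f$, and its zeros lie in $\partial O$.
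\end{proof}

A \emph{castle} is a finite family of finite sets $S_k\subseteq G$ and open sets $V_k\subseteq X$ such that the sets $g\inv V_k$, for all $k$ and $g\in S_k$, are pairwise disjoint. By \cite[Theorem 5.6]{KS}, a free $G$-space with small boundaries has, for every $\epsilon>0$, castles with arbitrarily invariant shapes $S_k$ such that
\begin{equation}\label{eq:castle}
\sum\nolimits_k|S_k|\,\mu(V_k)>1-\epsilon\quad\text{for all }\mu\in\cM(X).
\end{equation}

We call a $G$-space \emph{regular} if it is connected, free and minimal and has small boundaries. The inverse limit of a sequence of strict extensions of regular spaces is regular, and it is a strict extension of each term.

\subsection{Negligible complexes}

A \emph{lattice} is a $G$-module that is free as an abelian group. Tensor products over $\Z$ carry the diagonal action, and $\pd$ denotes projective dimension over $\Z G$. Tensoring with a lattice does not increase $\pd$.

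For a cochain complex $\cC$ of $G$-modules which is bounded below, put $\cH^n(\cC)=H^n(\Z\otimes^{\mathbb L}_{\Z G}\cC)$. These groups are invariant under quasi-isomorphisms, have long exact sequences, and commute with direct limits. For a module $U$ placed in degree $q$, which we write as $U[-q]$, we have $\cH^n(U[-q])=H_{q-n}(G;U)$.

\begin{definition}
The complex $\cC$ is \emph{negligible} if, for every lattice $V$,
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item $\cH^n(\cC\otimes V)=0$ for $n\leq0$, and
\item $\cH^1(\cC\otimes V)$ is a free abelian group.
\end{enumerate}
It is \emph{strongly negligible} if the groups $\cH^1(\cC\otimes V)$ vanish as well.
\end{definition}

Taking $V=\Z G$ shows that $H^1(\cC)$ is then free abelian, respectively zero. A map with negligible cone is injective on $\cH^1$ with free cokernel, because subgroups of free abelian groups are free. Hence the limit of a sequence $0\to\cC_1\to\cC_2\to\cdots$ of maps with (strongly) negligible cones is (strongly) negligible. This applies to filtrations, and in particular to the filtration of $\cC$ by its truncations $\tau^{\leq q}\cC$, whose quotients are $H^q(\cC)[-q]$.

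\begin{lemma}\label{lem:pd}
Suppose $G$ permutes the summands of a module $U=\bigoplus_\omega U_\omega$, and that the stabiliser of each index $\omega$ is virtually $\Z^k$ for some $k\leq d$. Then $H_p(G;U)=0$ for $p>d$, and $\pd U\leq d$ if $U$ is a lattice. Moreover, if $U$ is any lattice with $\pd U\leq1$, then $U[-q]$ is negligible for $q\geq2$.
\end{lemma}

\begin{proof}
The module is a sum of modules induced from the stabilisers. These are torsion-free, so they have cohomological dimension at most $d$ by Serre's theorem \cite[Theorem VIII.3.1]{Bro}. This gives the first two claims. For the last, $H_p(G;U\otimes V)$ vanishes for $p>1$, and for $p=1$ it embeds in the coinvariants of a projective module.
\end{proof}

We will apply this to summands indexed by nonempty finite subsets of $G/K$, where $K\cong\Z^d$. The stabiliser of such a subset has a subgroup of finite index that lies in a conjugate of $K$.

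Let $C^*(X)$ be the Alexander--Spanier complex of a $G$-space $X$, and let $\widetilde C^*(X)$ be its quotient by the constants. For an equivariant map $\pi\colon X'\to X$, we write $\cone(\pi)$ for the cone of $C^*(X)\to C^*(X')$. If $\pi$ is surjective with connected fibres, then the truncations of $R\pi_*\Z$ filter $\cone(\pi)$, up to quasi-isomorphism, with quotients
\begin{equation}\label{eq:leray}
R\Gamma(X;R^q\pi_*\Z)[-q],\qquad q\geq1.
\end{equation}
Using functorial resolutions, this is a filtration by complexes of $G$-modules.

Let $B$ be a compact metrizable space, and let $\Phi\subseteq X\times B$ be a closed set whose slices $\Phi(x)$ are nonempty and connected. We put
\[
X[\Phi]\coloneqq\{(x,v)\in X\times B^G: v(g)\in\Phi(g\inv x)\text{ for all }g\in G\}.
\]
This is a $G$-space for the diagonal action, where $(gv)(h)=v(g\inv h)$.

\begin{lemma}\label{lem:bernoulli}
Let $\pi\colon X[\Phi]\to X$ and $p\colon\Phi\to X$ be the projections, and let $V$ be a lattice. Then $\cH^n(\cone(\pi)\otimes V)$ vanishes for $n\leq0$, and for $n=1$ it is isomorphic to $H^0(X;R^1p_*\Z)\otimes V$.
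\end{lemma}

\begin{proof}
The stalk of $R^q\pi_*\Z$ at $x$ is $H^q(\prod_g\Phi(g\inv x))$. For a finite set $F\subseteq G$, let $R^q_F$ be the corresponding sheaf formed using only the coordinates $v(g)$ with $g\in F$. A choice of base points in the factors gives commuting idempotents on the stalk. They split it into summands indexed by the finite subsets of $G$, and the stalk of $R^q_F$ is the sum over the subsets of $F$.

It follows that, for $q\geq1$, the sheaf $R^q\pi_*\Z$ has an exhaustive invariant filtration with quotients
\[
\bigoplus_{|F|=k}\Bigl(R^q_F\Big/\sum\nolimits_{F'\subsetneq F}R^q_{F'}\Bigr),\qquad k\geq1.
\]
Since $G$ is torsion-free, it permutes these summands freely. Sheaf cohomology on $X$ commutes with direct limits, so the complex \eqref{eq:leray} is filtered by complexes whose cohomology lies in degrees at least $q$ and is induced from the trivial subgroup. After tensoring with $V$, it therefore has $\cH^n=0$ for $n<q$. For $q=1$, the K\"unneth formula gives $R^1\pi_*\Z=\bigoplus_gg_*R^1p_*\Z$, and the formula for $\cH^1$ follows.
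\end{proof}

\section{A connected minimal action with prescribed measures}\label{sec:base}

The aim of this section is the following theorem, which provides the base of all later extensions.

\begin{theorem}\label{thm:base}
For every nonempty metrizable Choquet simplex $T$, there is a regular $G$-space $Y$ such that $\cM(Y)\cong T$ and $\widetilde C^*(Y)$ is strongly negligible.
\end{theorem}

The space $Y$ will be an inverse limit of subshifts $W\subseteq\mathbb A^G$ over compact metrizable alphabets $\mathbb A$. They will be of \emph{finite type}, meaning that $W$ is defined by requiring each $(g\inv w)|_E$ to lie in a closed subset of $\mathbb A^E$, for some finite \emph{window} $E\ni1$. A continuous function on $W$ is \emph{local} if it depends on finitely many coordinates. We call a nonempty compact space \emph{$1$-acyclic} if it is connected and its $H^1$ vanishes. By the Vietoris--Begle theorem, a compact space that maps onto a $1$-acyclic space with $1$-acyclic fibres is $1$-acyclic.

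\begin{definition}
A \emph{rule} on $W$ is a closed set $\Phi\subseteq W\times B$ whose slices $\Phi(w)$ are $1$-acyclic and depend only on the restriction of $w$ to a finite window. For $s\in G\setminus\{1\}$, let
\[
O(s)\coloneqq\{x\in(S^7)^G: x(g)\perp x(gs)\text{ for all }g\in G\}.
\]
Let $\cW$ be the class of subshifts obtained from a point by finitely many operations of the form $W\mapsto W\times O(s)$ and $W\mapsto W[\Phi]$, where $\Phi$ is a rule.
\end{definition}

Members of $\cW$ are connected and of finite type. The class $\cW$ is closed under finite products and contains $[0,1]^G$. Note also that $s$ fixes no point of $O(s)$.

\begin{lemma}\label{lem:Wcoh}
If $W\in\cW$, then $\widetilde C^*(W)$ is strongly negligible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bernoulli}, the projection $W[\Phi]\to W$ has strongly negligible cone. Since $S^7$ is parallelisable, $O(s)$ is a product of copies of $S^7\times(S^6)^{\Z}$ indexed by $G/\gen s$. So for $q>0$, the module $H^q(O(s))$ is a sum of free abelian groups indexed by the nonempty finite subsets of $G/\gen s$, and it vanishes if $q<6$. By Lemma~\ref{lem:pd}, the modules $H^p(W)\otimes H^q(O(s))\otimes V$ have no group homology above degree $1$. By \eqref{eq:leray}, the projection $W\times O(s)\to W$ has strongly negligible cone as well.
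\end{proof}

The next lemma allows us to overwrite a finite part of a configuration by means of rules.

\begin{lemma}\label{lem:fill}
For each $W\subseteq\mathbb A^G$ in $\cW$, there is a finite set $R\ni1$ with the following property. For every finite $S\subseteq G$, there are rules $\Phi^S$ and $\Phi^S_p$, for $p\in W$, with values in $\mathbb A^{SR}$, such that for all $w,p\in W$:
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} $\Phi^S(w)$ contains $w|_{SR}$ and $\Phi^S_p(w)$;
\item\label{F2} replacing $w|_{SR}$ by any element of $\Phi^S(w)$ gives an element of $W$; and
\item\label{F3} every element of $\Phi^S_p(w)$ agrees with $p$ on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $O(s)$, take $R=\{1,s,s\inv\}$. Let $\Phi^S(w)$ consist of all replacements that give an element of $O(s)$, and let $\Phi^S_p(w)$ consist of those that agree with $p$ on $S$. No constraint links $S$ to the complement of $SR$. If we choose the undetermined values one at a time, then each has to be orthogonal to at most two given vectors, so it ranges over a sphere of dimension at least $5$. Both sets are therefore $1$-acyclic.

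The property survives enlarging $R$, and hence passes to products. Now suppose it holds for $W$, and let $\Theta$ be a rule on $W$ with window $E$. For $W[\Theta]$, take $R'=ERE\inv$. The admissible replacements $(\tilde w,\tilde v)$ of $(w,v)$ are obtained by modifying $w$ with an element of $\Phi^{SE}(w)$, and then choosing $\tilde v(g)\in\Theta(g\inv\tilde w)$ freely for $g\in SR'$. For the rule attached to $(p,p')\in W[\Theta]$, we use $\Phi^{SE}_p(w)$ instead and require $\tilde v=p'$ on $S$; this is possible because $\tilde w=p$ on $SE$. In both cases, we obtain a set that maps onto a $1$-acyclic set with $1$-acyclic fibres. These sets have closed graph, depend on finitely many coordinates, and satisfy \ref{F1}--\ref{F3}.
\end{proof}

\begin{lemma}\label{lem:patterns}
Each $W\in\cW$ has an invariant measure of full support. Moreover, let $\nu\in\cM(W)$, let $\cF$ be a finite set of local functions, and let $\epsilon>0$. Then for every sufficiently invariant $S$, there is $p\in W$ with
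\[
\Bigl|\frac1{|S|}\sum_{g\in S}f(g\inv p)-\nu(f)\Bigr|<\epsilon\quad\text{for all }f\in\cF.
\]
\end{lemma}

\begin{proof}
Given $p\in W$ and a finite set $S$, choose a maximal disjoint family of translates $gSR$. By Lemma~\ref{lem:fill} and compactness, some element of $W$ agrees with $gp$ on each of the sets $gS$. Its orbit closure is covered by finitely many translates of $\{w: w|_S=p|_S\}$, so this set is not null. A countable convex combination of the resulting measures has full support.

For the second claim, the quasi-tiling theorem \cite{OW} covers all but a small proportion of $S$ by disjoint subsets $S_l$ which are as invariant as we wish and whose sizes are bounded independently of $S$. Choose independent samples $w_l$ from $\nu$. If $S$ is large, Chebyshev's inequality shows that, for some outcome, $|S|\inv\sum_l\sum_{g\in S_l}f(g\inv w_l)$ is close to $\nu(f)$ for all $f\in\cF$. By Lemma~\ref{lem:fill}, there is $p\in W$ which agrees with $w_l$ on $\{g: gR\subseteq S_l\}$ for each $l$. This $p$ is as required.
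\end{proof}

Before we can write these patterns on tiles, we need a member of $\cW$ that supplies the tiles.

\begin{lemma}\label{lem:tiles}
Let $d\geq1$ and $\epsilon>0$. There are $\Omega\in\cW$, measures $\lambda_1,\dots,\lambda_d\in\cM(\Omega)$, and finitely many local real functions $b_k$ on $\Omega$, with labels $i(k)\in\{1,\dots,d\}$ and arbitrarily invariant finite sets $S_k$, such that:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} the sets $g\inv\{b_k\geq0\}$, for all $k$ and $g\in S_k$, are pairwise disjoint;
\item\label{C2} $\sum_k|S_k|\,\mu(b_k>0)>1-\epsilon$ for all $\mu\in\cM(\Omega)$; and
\item\label{C3} $\lambda_i(b_k>0)=0$ whenever $i\neq i(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show how to make zero sets small.

\begin{claim*}
Let $W\in\cW$, let $a\colon W\to[-1,1]$ be local, and let $\eta>0$. Finitely many of the defining operations of $\cW$ turn $W$ into a space $W'$ with a local function $a'\colon W'\to[-1,1]$ such that $a'=a$ wherever $|a|=1$, and $\mu(|a'|<1)<\eta$ for all $\mu\in\cM(W')$.
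\end{claim*}

Choose a finite set $E$ with $2/|E|<\eta$, and multiply $W$ by $O(s)$ for each $s\in EE\inv\setminus\{1\}$. Using small caps in the spheres at the coordinate $1$, we find local functions $c_1,\dots,c_r$ such that the sets $\{c_j>0\}$ cover the space and, for each $j$, the sets $g\inv\{c_j\geq0\}$ with $g\in E$ are disjoint.

Starting with $a_0=a$, we add one rule for each $j$. Let $a^\flat$ be $2a_{j-1}$ truncated to $[-1,1]$, and consider the face
\[
F(w)\coloneqq\bigl\{y\in[-1,1]^E: y_g=a^\flat(g\inv w)\text{ whenever }|a_{j-1}(g\inv w)|>\tfrac12\bigr\}
\]
of the cube. Let $\Phi(w)$ be the single point $(a^\flat(g\inv w))_{g\in E}$ if $c_j(w)<0$, the face $F(w)$ if $c_j(w)=0$, and the $2$-skeleton of $F(w)$ if $c_j(w)>0$. As $F(w')$ is a face of $F(w)$ for $w'$ near $w$, this is a rule. On the extended space, put
\[
a_j(w,v)\coloneqq a^\flat(w)+\sum_{g\in E}\bigl(v(g\inv)_g-a^\flat(w)\bigr).
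\]
The term indexed by $g$ vanishes unless $c_j(gw)\geq0$, so at most one term is nonzero. Hence $a_j$ takes values in $[-1,1]$, and $a_j=a_{j-1}$ wherever $|a_{j-1}|=1$. If $c_j(w)>0$, then $a_j(g\inv(w,v))=v(1)_g$ for $g\in E$, and at most two of these numbers have modulus less than $1$. So for $a'=a_r$ and every point $w'$, at most two $g\in E$ satisfy $|a'(g\inv w')|<1$. This proves the claim.

Given a local real function $f$ and $\delta>0$, apply the claim to the truncation $a$ of $f/\delta$ to $[-1,1]$. Then $f+\delta(a'-a)$ is within $2\delta$ of $f$ and vanishes only where $a'$ does. Now start from $[0,1]^G$ and perform a sequence of operations that includes multiplication by every $O(s)$ and the above procedure for a dense set of local functions at every stage, with $\delta$ and $\eta$ tending to $0$. The inverse limit $\Omega_\infty$ is free, and it has small boundaries by Lemma~\ref{lem:sbp}.

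Choose $\lambda_1,\dots,\lambda_d\in\cM(\Omega_\infty)$ lying over distinct fixed points of $[0,1]^G$. Their supports have disjoint open neighbourhoods $U_1,\dots,U_d$ whose union has null complement. Take a castle satisfying \eqref{eq:castle}, intersect its bases with the sets $U_i$, and label the resulting bases $V_k$ accordingly. Finally, choose local functions $b_k$ at a finite stage $\Omega$ such that $\{b_k\geq0\}\subseteq V_k$ and $\{b_k>0\}$ contains a large enough compact subset of $V_k$. Since $\Omega_\infty\to\Omega$ is surjective, Conditions~\ref{C1}--\ref{C3} hold in $\Omega$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $W\in\cW$ and $\nu_1,\dots,\nu_d\in\cM(W)$, let $\cF$ be a finite set of local real functions on $W$, and let $\epsilon>0$. Then there are $W'\in\cW$ and an equivariant map $\psi\colon W'\to W$ with local coordinates such that:
\begin{enumerate}[label=\textup{(A\arabic*)}]
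\item\label{A1} there are $\nu_i'\in\cM(W')$ with $|\nu_i'(f\circ\psi)-\nu_i(f)|<\epsilon$ for all $f\in\cF$;
\item\label{A2} for each $\mu\in\cM(W')$, some convex combination $\nu$ of the $\nu_i$ satisfies $|\mu(f\circ\psi)-\nu(f)|<\epsilon$ for all $f\in\cF$; and
\item\label{A3} there is a finite $\Lambda\subseteq\R$ with $\mu(f\circ\psi\notin\Lambda)<\epsilon$ for all $f\in\cF$ and $\mu\in\cM(W')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be a window for $W$ and for the functions in $\cF$, and let $R$ be as in Lemma~\ref{lem:fill}. Apply Lemma~\ref{lem:tiles} with a small tolerance $\delta$. Put $S_k'=\{g: gRE\inv E\subseteq S_k\}$. We take the shapes so invariant that $gE\subseteq S_k'$ for all but a proportion $\delta$ of the $g\in S_k$, and that Lemma~\ref{lem:patterns} provides $p_k\in W$ whose averages over $S_k$ are within $\delta$ of $\nu_{i(k)}$ on $\cF$. Define
\[
\Phi_k(\omega,w)\coloneqq
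\begin{cases}
\{w|_{S_k'R}\}&\text{if }b_k(\omega)<0,\\
\Phi^{S_k'}(w)&\text{if }b_k(\omega)=0,\\
\Phi^{S_k'}_{p_k}(w)&\text{if }b_k(\omega)>0.
\end{cases}
\]
By \ref{F1}, this is a rule on $\Omega\times W$. Let $W'=(\Omega\times W)[\prod_k\Phi_k]$.

For $w'=(\omega,w,(v_k)_k)$, let $\psi(w')$ be obtained from $w$ by writing $v_k(h)$ on $hS_k'R$ whenever $b_k(h\inv\omega)\geq0$. By \ref{C1}, the corresponding sets $hS_k$ are disjoint, so each window $gE$ meets at most one of the modified regions. Thus $\psi(w')\in W$ by \ref{F2}. To see that $\psi$ is continuous, fix $g\in G$ and consider the finitely many pairs $(k,h)$ with $g\in hS_k'R$. On the closed set where $b_k(h\inv\omega)\geq0$, we have $\psi(w')(g)=v_k(h)(h\inv g)$. On the closed set where all of these values equal $w(g)$, we have $\psi(w')(g)=w(g)$. These closed sets cover $W'$.

If $b_k(\omega)>0$, then $\psi(w')$ agrees with $p_k$ on $S_k'$. So $f(g\inv\psi(w'))=f(g\inv p_k)$ for all $f\in\cF$ and all $g$ with $gE\subseteq S_k'$. Together with \ref{C2}, this gives \ref{A3}, as well as
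\[
\mu(f\circ\psi)=\sum\nolimits_k|S_k|\,\mu(b_k>0)\,\nu_{i(k)}(f)+O(\delta)
\]
uniformly in $f\in\cF$ and $\mu\in\cM(W')$. Condition~\ref{A2} follows. By \ref{C3}, Condition~\ref{A1} holds for any invariant lift $\nu_i'$ of $\lambda_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Choose continuous affine functions $a_k\colon T\to[0,1]$, $k\geq1$, that separate points. Identifying $[0,1]$ with the constant configurations, we get an affine embedding
\[
\iota\colon T\to\cM([0,1]^G),\qquad \iota(\tau)=\sum\nolimits_k2^{-k}\bigl(a_k(\tau)\delta_{1/k}+(1-a_k(\tau))\delta_0\bigr).
\]
Enumerate $G\setminus\{1\}$ as $s_1,s_2,\dots$, and fix a metric on $T$. We construct $W_n\in\cW$, maps $\psi_n\colon W_{n+1}\to W_n$, and continuous affine injections $\sigma_n\colon T\to\cM(W_n)$ whose values have full support. Let $W_1=[0,1]^G$, and let $\sigma_1$ be the average of $\iota$ and a measure of full support.

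Given $W_n$ and $\sigma_n$, choose a finite set $\cF_n$ of local real functions that contains the pullback of $\cF_{n-1}$, and choose $0<\epsilon_n\leq\epsilon_{n-1}/2$. By compactness of $T$, we can do so in such a way that
\begin{enumerate}[label=\textup{(\roman*)}]
\item if $\tau,\tau'$ are at distance at least $1/n$, then $|\sigma_n(\tau)(f)-\sigma_n(\tau')(f)|>4\epsilon_n$ for some $f\in\cF_n$; and
\item $\sigma_n(\tau)(f)>2\epsilon_n$ for all $\tau$ and all nonzero $f\geq0$ in $\cF_n$.
\end{enumerate}
We also fix a countable dense set of local functions on $W_n$ that is closed under $f\mapsto\max(f-1,0)$, and we arrange that each of them is eventually pulled back into some $\cF_m$.

By \cite{LL}, $T$ is an inverse limit of finite-dimensional simplices under affine surjections. Lifting the vertices of one of them, we find $\tau_1,\dots,\tau_d\in T$ and continuous affine functions $\kappa_i\geq0$ with sum $1$ such that $\tau\mapsto\sum_i\kappa_i(\tau)\tau_i$ is as close to the identity as we wish. Apply Lemma~\ref{lem:approx} to $\nu_i=\sigma_n(\tau_i)$, $\cF_n$ and $\epsilon_n/2$. Put $W_{n+1}=W'\times O(s_n)\times[0,1]^G$, and let $\psi_n$ be $\psi$ composed with the projection. With $\lambda\in\cM(O(s_n))$ arbitrary and $\nu\in\cM(W_{n+1})$ of full support, let
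\[
\sigma_{n+1}(\tau)\coloneqq(1-2\eta)\sum\nolimits_i\kappa_i(\tau)\,\nu_i'\otimes\lambda\otimes\delta_0+\eta\,\nu_1'\otimes\lambda\otimes\iota(\tau)+\eta\,\nu .
\]
The last marginal shows that $\sigma_{n+1}$ is injective. For a fine enough choice of the $\kappa_i$ and for small $\eta>0$, we have $|\sigma_{n+1}(\tau)(f\circ\psi_n)-\sigma_n(\tau)(f)|<\epsilon_n$ for all $\tau\in T$ and $f\in\cF_n$.

Let $Y=\varprojlim W_n$. It is connected and free, and $\widetilde C^*(Y)$ is strongly negligible by Lemma~\ref{lem:Wcoh} and continuity of cohomology. The images of $\sigma_m(\tau)$ in $\cM(W_n)$ converge as $m\to\infty$. Their limits define a continuous affine map $\sigma\colon T\to\cM(Y)$ with
\[
|\sigma(\tau)(f)-\sigma_n(\tau)(f)|\leq2\epsilon_n\quad\text{for }f\in\cF_n.
\]
This map is injective by (i). Its range is dense by \ref{A2}, so it is surjective. By (ii), every $\sigma(\tau)$ has full support, so $Y$ is minimal. Lastly, by \ref{A3}, subtracting a suitable small constant from $f\in\cF_n$ gives a function whose zero set has measure less than $\epsilon_n$ for all of $\cM(Y)$. So $Y$ has small boundaries by Lemma~\ref{lem:sbp}.
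\end{proof}

\section{The reduction to dimension one}\label{sec:curve}

We call a connected $G$-space $X$ \emph{tame} if $\tau^{\geq2}C^*(X)$ is negligible. This holds if $H^q(X)[-q]$ is negligible for all $q\geq2$. It also holds for the space $Y$ of Theorem~\ref{thm:base}, for which $H^1(Y)=0$.

\begin{proposition}\label{prop:thin}
Every tame regular $G$-space $X$ has a strict extension $X'$ which is a regular curve and for which there is an exact sequence
\[
0\to H^1(X)\to H^1(X')\to L\to0
\]
with $L[-1]$ negligible and $H_0(G;L)$ of infinite rank.
\end{proposition}

Explicitly, $L$ is a lattice, $H_0(G;L)$ is free, and $H_p(G;L\otimes V)=0$ for $p\geq1$ and every lattice $V$. The proof repeats the following construction.

\begin{lemma}\label{lem:blowup}
Let $X$ be regular, let $C\subseteq X$ be closed and null, and let $U\supseteq C$ be open. Let $s_0\colon U\setminus C\to S^{n-1}$ be continuous, where $n\geq2$. Then there is a strict extension $\pi\colon X'\to X$ with connected fibres such that:
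\begin{enumerate}[label=\textup{(B\arabic*)}]
\item $X'$ is regular and $\cone(\pi)$ is negligible; and
\item there is a continuous map $s'\colon\pi\inv(U)\to S^{n-1}$ that equals $s_0\circ\pi$ outside a compact set.
\end{enumerate}
If $n=2$, $U=X$ and $C$ is a point, then the class of $s'$ generates $\cH^1(\cone(\pi))\cong\Z$.
\end{lemma}

\begin{proof}
We may assume $C\neq\emptyset$. Choose $\beta\in C_c(U,[0,1])$ equal to $1$ on an open set $V\supseteq C$. Invariant measures have full support, so $X_0=X\setminus GC$ is a dense $G_\delta$-set. Also, $X$ has no isolated points.

We first make $s_0$ oscillate near $C$. For a nonempty finite $F\subseteq G$, put $C_F=\bigcap_{g\in F}gC$. Choose a sequence $(F_k,x_k,v_k)$ with $(x_k,v_k)\in C_{F_k}\times(S^{n-1})^{F_k}$ such that, for each $F$, every point of $C_F\times(S^{n-1})^F$ is a cluster point of the terms with $F_k=F$. Choose points $y_k\in X_0$ in distinct orbits, within $1/k$ of $x_k$, such that $g\inv y_k$ lies in $V$ and within $1/k$ of $C$ for all $g\in F_k$.

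By freeness, these points $g\inv y_k$ are distinct, and they accumulate only on $C$. They thus have disjoint neighbourhoods in $V\setminus C$ that form a locally finite family in $X\setminus C$. On each neighbourhood, multiply $s_0$ by a path in $SO(n)$ evaluated at a bump function. In this way, we obtain a continuous $s\colon U\setminus C\to S^{n-1}$ with $s=s_0$ off $V$ and
\begin{equation}\label{eq:osc}
s(g\inv y_k)=v_k(g)\quad\text{for all }k\text{ and }g\in F_k.
\end{equation}

Let $w=\beta s$, extended by zero to $X\setminus C$. Put $\Phi(x)=\{w(x)\}$ for $x\notin C$ and $\Phi(x)=S^{n-1}$ for $x\in C$, and let $X'=X[\Phi]$. The projection $\pi$ is injective over $X_0$, so it is a strict extension. We let $s'$ be $v(1)$ over $V$ and $s\circ\pi$ over $U\setminus C$. In Lemma~\ref{lem:bernoulli}, the group $H^0(X;R^1p_*\Z)$ is $C(C,\Z)$ if $n=2$ and zero otherwise. So $\cone(\pi)$ is negligible, and the last claim follows because $s'$ has degree one on $\Phi(x)$ for $x\in C$.

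By \eqref{eq:osc} and continuity of $w$, the set $\pi\inv(X_0)$ is dense in $X'$. A nonempty closed invariant subset of $X'$ maps onto $X$, so it contains $\pi\inv(X_0)$. Thus $X'$ is minimal. It is clearly free and connected.

It remains to check small boundaries. Let $B,B'\subseteq\R^n$ be open balls with $\overline B\subseteq B'$. Cover $w\inv(\overline B)$ by a countable family of open subsets of $w\inv(B')$ which have null boundaries and which is locally finite in $X\setminus C$. Let $O$ be its union. The open set $\pi\inv(O)\cup\{v(1)\in B\}$ lies between $\{v(1)\in B\}$ and $\{v(1)\in B'\}$, and its boundary lies over the null set $\partial O\cup C$. The translates of these sets, together with the preimages of open subsets of $X$ with null boundary, generate the topology of $X'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Let $\mathfrak U$ be a finite open cover of $X$, and let $f$ be the map to its nerve given by a partition of unity. Suppose the nerve has a maximal simplex of dimension $n\geq2$, and identify it with the unit ball of $\R^n$. Let $U$ be the preimage of the open ball. Applying \ref{S2} to the first coordinate and using a cut-off, we change $f$ slightly on a compact subset of $U$ so that $C=f\inv(0)$ is null.

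Apply Lemma~\ref{lem:blowup} to $s_0=f/|f|$. The map which equals $s'$ over $U$ and $f\circ\pi$ elsewhere is continuous and misses the open simplex. It sends each $x'$ into the smallest closed simplex containing $f(\pi(x'))$. After finitely many such steps, we reach a map into the $1$-skeleton. The preimages of the open stars of the vertices then refine the pullback of $\mathfrak U$, and no three of them intersect.

We repeat this for a cofinal sequence of covers of every space that is constructed along the way. We also insert infinitely many blow-ups with $n=2$, $U$ the whole space, $C$ a point and $s_0$ constant. The inverse limit $X'$ is a regular curve and a strict extension of $X$ with connected fibres. In particular, $H^1(X)\to H^1(X')$ is injective and $H^q(X')=0$ for $q\geq2$. So $L[-1]$ is the cone of
\[
\tau^{\leq1}C^*(X)\to C^*(X)\to C^*(X').
\]
This is a countable composition of maps with negligible cones, so $L[-1]$ is negligible. Each blow-up of a point adds a summand $\Z$ to $\cH^1(L[-1])=H_0(G;L)$.
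\end{proof}

\section{Torus extensions}\label{sec:torus}

\subsection{Generic cocycles}

Suppose $G$ has a subgroup $\Gamma\times\gen t$ with $t\neq1$; the case $\Gamma=\{1\}$ is allowed. We call a countable $\Gamma$-module $M$ \emph{admissible} if it is free abelian and the $\Gamma$-homomorphisms $M\to\ell^1(\Gamma,\R)$ separate its points. Let $P=\Z G\otimes_{\Z\Gamma}M$. The endomorphism $\partial(g\otimes w)=gt\otimes w-g\otimes w$ of $P$ is injective. Its cokernel $\overline P$ is the lattice induced from the $(\Gamma\times\gen t)$-module $M$ on which $t$ acts trivially.

Given a $G$-space $X$ and $c\in\Hom_\Gamma(M,C(X,\T))$, extend $c$ equivariantly to $P$ and put
\[
X_c\coloneqq\{(x,z)\in X\times\Hom(P,\T): z(\partial\chi)=c(\chi)(x)\text{ for all }\chi\in P\}.
\]
This is a $G$-space under $g(x,z)=(gx,z\circ g\inv)$. Each $\chi\in P$ defines a function $\hat\chi(x,z)=z(\chi)$, and $t\cdot\hat w-\hat w=c(w)$ for $w\in M\subseteq P$. As $\overline P$ is free abelian, $X_c$ is a trivial principal bundle over $X$ whose fibre is the torus $\Hom(\overline P,\T)$. By the K\"unneth formula, there is an exact sequence of $G$-modules
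\begin{equation}\label{eq:H1}
0\to H^1(X)\to H^1(X_c)\to\overline P\to0.
\end{equation}
It is the pushout of $0\to P\xrightarrow{\partial}P\to\overline P\to0$ along the map $P\to H^1(X)$ induced by $c$. In particular, it does not change if we add a real-valued homomorphism to $c$.

\begin{proposition}\label{prop:generic}
Suppose $X$ is regular and $M$ is admissible. For each $c$ as above, there is $a\in\Hom_\Gamma(M,C(X,\R))$ such that $\mu(a(w))=0$ for all $\mu\in\cM(X)$ and $w\in M$, and such that $X_{c+a}$ is a regular strict extension of $X$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the closure of $\{(t-1)h: h\in\Hom_\Gamma(M,C(X,\R))\}$ in the Fr\'echet space $C(X,\R)^M$. Its elements have zero integrals. Fix $\epsilon>0$, a function $f\in C(X)$ with $\|f\|\leq1$, and $\chi\in P\setminus\partial P$. Put $\Psi=f\,\e(\hat\chi)$. We will show that
\[
\mathcal O\coloneqq\{a\in\mathcal A: |\lambda(\Psi)|<9\epsilon\text{ for all }\lambda\in\cM(X_{c+a})\}
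\]
is open and dense. By Baire's theorem, there is then an $a$ for which all invariant measures on $X_{c+a}$ annihilate all such functions $\Psi$. These measures are thus exactly the products of elements of $\cM(X)$ with Haar measure. It follows that the extension is strict and minimal and has small boundaries.

Openness holds because, if $a_n\to a$, every limit point of measures in $\cM(X_{c+a_n})$ lies in $\cM(X_{c+a})$. For density, we may absorb a given element of $\mathcal A$ into $c$, so it suffices to approximate $0$.

Write $\chi=\sum_jg_j\otimes w_j$. By admissibility, there is a $\Gamma$-homomorphism $\varphi\colon M\to\ell^1(\Gamma,\R)$ such that $\alpha=\sum_jg_j\varphi(w_j)\in\ell^1(G,\R)$ has nonzero sum $\alpha_0$ over some coset $k_0\gen t$. For $h_0\in C(X,\R)$, put $h(w)=\varphi(w)\cdot h_0$. Translation by $h$ is an isomorphism $X_c\to X_{c+(t-1)h}$ that pulls $\Psi$ back to $\Psi\,\e(\alpha\cdot h_0)$. Moreover, $\|(t-1)h(w)\|\leq\|\varphi(w)\|_1\|t\cdot h_0-h_0\|$. Given $\delta>0$, we therefore need $h_0$ with
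\begin{equation}\label{eq:goal}
\|t\cdot h_0-h_0\|\leq2\delta\quad\text{and}\quad|\lambda(\Psi\,\e(\alpha\cdot h_0))|<9\epsilon\ \text{ for all }\lambda\in\cM(X_c).
\end{equation}
Let $D=1/(\epsilon|\alpha_0|)$.

\begin{claim*}
If $S$ is sufficiently invariant, then for each $x\in X$ there is $\eta\colon G\to[0,D]$, supported in $S$ and with $|\eta(gt)-\eta(g)|\leq\delta$ for all $g$, such that every $\xi\in X_c$ over $x$ satisfies
\[
\Bigl|\sum_{g\in S}\Psi(g\inv\xi)\,\e\Bigl(\sum\nolimits_k\alpha(k)\eta(gk)\Bigr)\Bigr|<7\epsilon|S|.
\]
\end{claim*}

Choose $r$ with $\sum_{|n|>r}|\alpha(k_0t^n)|<|\alpha_0|/2$. For large $\ell$, there is a function $\zeta\colon\Z\to[0,1]$, supported in $[1,\ell]$ and with increments at most $\delta/D$, which equals $1$ on $[n-r,n+r]$ for at least $(1-\epsilon)\ell$ values of $n$. Call these values \emph{central}. Cover all but $\epsilon|S|$ points of $S$ by disjoint segments $\{bt,\dots,bt^\ell\}\subseteq S$. On these, put $\eta(bt^n)=\theta_b\zeta(n)$, where the $\theta_b$ are independent and uniform in $[0,D]$. Put $\eta=0$ elsewhere.

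For all but $3\epsilon|S|$ elements $g\in S$, we have $gk_0=bt^n$ for some $b$ and some central $n$. The coefficient of $\theta_b$ in $\sum_k\alpha(k)\eta(gk)$ then has modulus at least $|\alpha_0|/2$. So the expectation of $Z_g=\e(\sum_k\alpha(k)\eta(gk))$ has modulus at most $2/(\pi D|\alpha_0|)<\epsilon$.

Now fix numbers $y_g$ with $|y_g|\leq1$. The expectation of $\sum_{g\in S}y_gZ_g$ has modulus at most $4\epsilon|S|$, and changing one $\theta_b$ changes this sum by at most $2\pi D\ell\|\alpha\|_1$. The bounded differences inequality \cite{McD} gives
\[
\mathbb P\Bigl(\Bigl|\sum\nolimits_{g\in S}y_gZ_g\Bigr|>5\epsilon|S|\Bigr)\leq4\exp(-\gamma|S|),
\]
where $\gamma>0$ depends neither on $S$ nor on $(y_g)$.

For $\xi=(x,z)$, we have $\Psi(g\inv\xi)=f(g\inv x)\,\e(\sum_jz(gg_j\otimes w_j))$. Once $x$ is fixed, each function $g\mapsto z(g\otimes w_j)$ is determined up to an additive constant on every coset $g\gen t$. The vector $(\Psi(g\inv\xi))_{g\in S}$ therefore depends on at most $m=\sum_j|Sg_j\setminus Sg_jt|$ parameters in $\T$. It follows that these vectors have an $\epsilon$-net, for the supremum norm, of size at most $N^m$, where $N$ depends only on $\epsilon$ and $\chi$. If $S$ is sufficiently invariant, then $4N^m\exp(-\gamma|S|)<1$. The claim follows.

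Take a castle satisfying \eqref{eq:castle} whose shapes are as in the claim. By compactness, a function $\eta$ that works for $x$ works on a neighbourhood of $x$. Using small boundaries, we may thus subdivide the bases, discarding null sets, so that one function $\eta_i$ works throughout each base $V_i$. Choose $\beta_i\in C_c(V_i,[0,1])$ such that \eqref{eq:castle} still holds for the sets $\{\beta_i=1\}$. Define
\[
h_0(g\inv x)\coloneqq\beta_i(x)\eta_i(g)\quad\text{for }x\in V_i,\ g\in S_i,
\]
and let $h_0=0$ elsewhere. Then $\|t\cdot h_0-h_0\|\leq2\delta$.

If $\beta_i(x)=1$, then $(\alpha\cdot h_0)(g\inv x)$ differs from $\sum_k\alpha(k)\eta_i(gk)$ by at most $D\sum_{gk\notin S_i}|\alpha(k)|$. The average of this error over $g\in S_i$ is less than $\epsilon/2\pi$ if the shapes are sufficiently invariant. Integrating over the castle and over its complement now gives \eqref{eq:goal}.
\end{proof}

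\subsection{Prescribing the homology}

A \emph{datum} $(D_0,u,D_1,T,\rho)$ consists of countable abelian groups $D_0$ and $D_1$, an element $u\in D_0$, a nonempty metrizable Choquet simplex $T$, and a homomorphism $\rho\colon D_0\to\Aff(T)$ with $\rho(u)=1$. We put $Q=D_0/\Z u$ and write $\bar\rho\colon Q\to\Aff(T)/\Z$ for the induced map. We say that the datum is \emph{allowed} if $G$ contains $\Z^3$ or $Q$ is free.

Let $J=\bigoplus_{n\geq1}\Z e_n$ be the $\gen t$-module with $(t-1)e_1=0$ and $(t-1)e_{n+1}=e_n$.

\begin{lemma}\label{lem:module}
For an allowed datum, there are a subgroup $K=\Gamma\times\gen t$ of $G$, an admissible $\Gamma$-module $M$, and a subgroup $F\subseteq M$ such that:
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M1} $H_0(\Gamma;M)=Q$, $F$ maps onto $Q$, and $H_p(\Gamma;M)=0$ for $p\geq1$;
\item\label{M2} every additive map from $F$ to a $\Gamma$-module which factors through $Q$ extends to a $\Gamma$-homomorphism on $M$; and
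\item\label{M3} the lattice $N=\Z G\otimes_{\Z K}(M\otimes J)$ satisfies $\pd\Lambda^qN\leq1$ for all $q\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q$ is free, take $\Gamma=\{1\}$, any $t\neq1$, and $M=F=Q$. Then \ref{M3} follows from Lemma~\ref{lem:pd}.

Otherwise, take $K\cong\Z^3$ and $\Gamma=\gen{s_1,s_2}$. Choose a free abelian group $F$ of countable rank mapping onto $Q$, and a basis of the kernel. For each basis element $r$, adjoin to $\Z\Gamma\otimes F$ generators $w_{r,\omega}$ indexed by the nonempty words $\omega$ in $\{1,2\}$. Put $w_{r,\emptyset}=1\otimes r$, and let $M$ be the quotient by the relations
\[
w_{r,\omega}=(s_1-1)w_{r,\omega1}+(s_2-1)w_{r,\omega2}
\]
for all words $\omega$. These relations are independent over $\Z\Gamma$. On coinvariants, they become the independent elements $r$ and $w_{r,\omega}$, which gives \ref{M1}. For \ref{M2}, send the new generators to zero.

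Adding one relation at a time, we see that $M$ has a well-ordered filtration whose quotients are $\Z\Gamma$ or $(\Z\Gamma)^2/\Z\Gamma(s_1-1,s_2-1)$. The latter is isomorphic to the augmentation ideal of $\Z\Gamma$. So $M$ is free abelian, and it embeds in its localisation at $s_1-1$, which is a free module over $\Z\Gamma[(s_1-1)\inv]$. Regard the elements of this ring as rational functions on the dual torus of $\Gamma$. Multiplying by a smooth even real function that vanishes near $\{s_1=1\}$ and taking Fourier coefficients gives a $\Gamma$-homomorphism into $\ell^1(\Gamma,\R)$. These maps separate points, so $M$ is admissible.

For \ref{M3}, put $N_1=\Z[G/\gen t]$, $R=\Z[G/K]$ and $N_2=\ker(N_1\to R)$. Then $N$ has a well-ordered filtration with quotients $N_1$ and $N_2$. So for $q\geq2$, the module $\Lambda^qN$ has a well-ordered filtration in which each quotient is the tensor product of a lattice with one of
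\[
\Lambda^jN_1\ (j\geq1),\qquad\Lambda^jN_2\ (j\geq2),\qquad N_2\otimes N_2.
\]
By Auslander's lemma, it suffices to show that these have $\pd\leq1$. For $\Lambda^jN_1$, this is Lemma~\ref{lem:pd}. For the others, we use the exact sequences
\begin{gather*}
0\to N_2\otimes N_2\to N_1\otimes N_2\to R\otimes N_1\to R\otimes R\to0,\\
0\to\Lambda^jN_2\to\Lambda^jN_1\to\Lambda^{j-1}N_1\otimes R\to\cdots\to N_1\otimes\operatorname{Sym}^{j-1}R\to\operatorname{Sym}^jR\to0,
\end{gather*}
the second being the Koszul complex. By Lemma~\ref{lem:pd}, the last term of each has $\pd\leq3$, and the middle terms have $\pd\leq1$. As there are at least two middle terms, the first term has $\pd\leq1$.
\end{proof}

Recall that $H_1(\gen t;U)$ is the group of $t$-fixed elements of a module $U$, and that it maps to $H_1(G;U)$.

\begin{proposition}\label{prop:homology}
For an allowed datum, there are a regular curve $X$ with $\cM(X)=T$ and an element $t\in G\setminus\{1\}$ such that:
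\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} $H_0(G;H^1(X))=D_1$, $H_1(G;H^1(X))=Q$, and $H_p(G;H^1(X))=0$ for $p\geq2$; and
\item\label{H2} each $q\in Q$ is the image of the class of some $v\in C(X,\T)$ for which $t\cdot v-v$ lifts to a function $b\in C(X,\R)$ such that $\mu\mapsto\mu(b)$ represents $\bar\rho(q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will use the following consequence of the K\"unneth formula twice. Suppose $Z$ is a curve and $Z'\to Z$ is an extension that is topologically a product with a torus. If $U=H^1(Z')/H^1(Z)$, then there are exact sequences of $G$-modules
\begin{equation}\label{eq:kunneth}
0\to H^1(Z)\otimes\Lambda^{q-1}U\to H^q(Z')\to\Lambda^qU\to0.
\end{equation}

\emph{Step 1: the group $Q$.} Theorem~\ref{thm:base} and Proposition~\ref{prop:thin} give a regular curve $Y_0$ with $\cM(Y_0)=T$ and $H^1(Y_0)[-1]$ negligible. The map $C(Y_0,\R)\to\Aff(T)$ is surjective. Choose a linear section of it that preserves $1$. This lifts $\bar\rho$ to a homomorphism $Q\to C(Y_0,\R)/\Z$. By \ref{M2}, its composition with $F\to Q$ extends to a $\Gamma$-homomorphism
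\[
c_0\colon M\to C(Y_0,\R)/\Z\subseteq C(Y_0,\T).
\]
Inductively, let $Y_{n+1}=(Y_n)_{c_n+a_n}$ be given by Proposition~\ref{prop:generic}, and let $c_{n+1}\colon M\to C(Y_{n+1},\T)$ be the map $w\mapsto\hat w$. The inverse limit $Y_\infty$ is a regular strict extension of $Y_0$. The values of $c_0$ are null-homotopic, so \eqref{eq:H1} gives
\[
H^1(Y_\infty)=H^1(Y_0)\oplus N,
\]
where $w\otimes e_n$ is the class of the function $\hat w$ on $Y_n$. By \eqref{eq:kunneth}, \ref{M3} and Lemma~\ref{lem:pd}, the space $Y_\infty$ is tame.

On $M\otimes J$, the map $t-1$ is surjective with kernel $M\otimes e_1$. Shapiro's lemma and the Hochschild--Serre spectral sequence therefore give $H_p(G;N)=H_{p-1}(\Gamma;M)$. By \ref{M1}, this is $Q$ for $p=1$ and zero otherwise. If $w\in F$ maps to $q\in Q$, then $q$ is the image of the $t$-fixed class $w\otimes e_1$. The function $v=\hat w$ on $Y_1$ satisfies $t\cdot v-v=c_0(w)+a_0(w)$, and $a_0(w)$ has zero integrals. So \ref{H2} holds for $Y_\infty$.

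Let $X_1$ be obtained from $Y_\infty$ by Proposition~\ref{prop:thin}. Then $H^1(X_1)$ is a lattice with the same homology as $N$ in positive degrees, and $H_0(G;H^1(X_1))$ is free of infinite rank. Choose a surjection $\theta_1$ from this group onto $D_1$.

\emph{Step 2: the group $D_1$.} Suppose we have a regular curve $X_n$ for which $H^1(X_n)$ is a lattice, and a surjection $\theta_n\colon H_0(G;H^1(X_n))\to D_1$ with free kernel $M_n$. Lift the inclusion of $M_n$ to a homomorphism $c\colon M_n\to C(X_n,\T)$. Apply Proposition~\ref{prop:generic} with the trivial group in place of $\Gamma$, and call the resulting extension $Z_n$.

Here $\overline P=\Z[G/\gen t]\otimes M_n$. Its homology is $M_n$ in degrees $0$ and $1$ and vanishes otherwise. The connecting map $H_1(G;\overline P)\to H_0(G;H^1(X_n))$ of \eqref{eq:H1} is the inclusion of $M_n$, up to sign. So $H^1(X_n)\to H^1(Z_n)$ is an isomorphism on homology in positive degrees. In degree zero, it is $\theta_n$ followed by an embedding of $D_1$ with free cokernel.

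By \eqref{eq:kunneth} and Lemma~\ref{lem:pd}, $Z_n$ is tame. Let $X_{n+1}$ be obtained from it by Proposition~\ref{prop:thin}. Then $H^1(X_{n+1})$ is a lattice, its homology in positive degrees is unchanged, and $H_0(G;H^1(X_{n+1}))$ is the direct sum of $D_1$ and a free group. Let $\theta_{n+1}$ be the projection onto $D_1$.

The limit $X=\varprojlim X_n$ is a regular curve and a strict extension of $Y_\infty$. Since homology commutes with direct limits, it satisfies \ref{H1}, and it inherits \ref{H2} from $Y_\infty$.
\end{proof}

\section{Crossed products and their invariants}\label{sec:main}

\subsection{The realisation theorem}

We can now state the main construction in terms of C*-algebras.

\begin{theorem}\label{thm:realise}
Let $G$ be a nontrivial countable torsion-free amenable group, and let $(D_0,u,D_1,T,\rho)$ be a datum. Suppose that $G$ contains $\Z^3$ or that $D_0/\Z u$ is free. Then there is a free minimal action of $G$ on a curve $X$ such that $C(X)\rtimes G$ is classifiable with invariant
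\[
\Bigl(D_0\oplus\widetilde K_0(C^*(G)),\ (u,0),\ D_1\oplus K_1(C^*(G)),\ T,\ \rho\oplus0\Bigr).
\]
\end{theorem}

\begin{remark}
The algebra in Theorem~\ref{thm:realise} is a C*-blend of $C(X)$ and $C^*(G)$. Since $G$ is given in advance, its decompositions are inherited as well. If $G$ is a Zappa--Sz\'ep product $G_1\bowtie G_2$, then by \cite{BPRRW,DL} the algebra is a C*-blend of $C(X)\rtimes G_1$ and $C(X)\rtimes G_2$ over their common Cartan subalgebra $C(X)$.
\end{remark}

Our proof uses two known results. First, the Baum--Connes isomorphism \cite{HK} and the skeletal filtration of $EG$ give, for each separable $G$-C*-algebra $B$, a convergent spectral sequence
\[
E^2_{p,q}=H_p(G;K_q(B))\Longrightarrow K_{p+q}(B\rtimes G);
\]
see \cite[Section 6.10]{Kas}. We write $F_p$ for the associated filtration. The sequence is natural in $B$ and for inclusions of subgroups, and for an infinite cyclic group it is the Pimsner--Voiculescu sequence.

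Second, we need the rotation number formula \cite{Exe87}. Suppose $X$ is connected and $x\in K_0(C(X)\rtimes\gen t)$ has Pimsner--Voiculescu boundary $[v]$, where $v\in C(X,\T)$. If $b\in C(X,\R)$ lifts $t\cdot v-v$, then $\tau_\mu(x)=\pm\mu(b)$ modulo $\Z$ for every invariant measure $\mu$. The sign depends only on conventions.

\begin{proof}[Proof of Theorem~\ref{thm:realise}]
Let $X$ be as in Proposition~\ref{prop:homology}, and put $A=C(X)\rtimes G$. This algebra is classifiable with trace simplex $T$. As $X$ is a curve, $K^0(X)=\Z$ and $K^1(X)=H^1(X)$.

Complete the unital inclusion to an exact triangle $\C\to C(X)\to B$ in $KK^G$. Then $K_0(B)=0$ and $K_1(B)=H^1(X)$. By \ref{H1}, the spectral sequence of $B$ collapses and gives $K_0(B\rtimes G)=Q$ and $K_1(B\rtimes G)=D_1$.

In the spectral sequence of $C(X)$, no differentials leave the columns $p=0,1$, and the odd rows map isomorphically to those of $B$ on the second page. Hence $F_0K_1(A)$ maps isomorphically onto $D_1$, and $F_1K_0(A)$ maps onto $Q$ with kernel $F_0K_0(A)=\Z[1]$. The boundary maps of the triangle therefore vanish, and
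\[
K_0(A)=F_1K_0(A)\oplus\widetilde K_0(C^*(G)),\qquad K_1(A)=D_1\oplus K_1(C^*(G)).
\]
Every $\tau_\mu$ restricts to the canonical trace of $C^*(G)$, so it vanishes on $\widetilde K_0(C^*(G))$.

It remains to identify $F_1K_0(A)$. The pairing induces a map $Q\to\Aff(T)/\Z$. By \ref{H2}, naturality for $\gen t\subseteq G$, and the rotation number formula, this map is $\pm\bar\rho$. After composing with the automorphism $-1$ of $Q$ if necessary, we may assume it is $\bar\rho$. The pairing is injective on $\Z[1]$, so
\[
F_1K_0(A)\cong\{(q,f)\in Q\times\Aff(T): f+\Z=\bar\rho(q)\}.
\]
The same description holds for $D_0$. In both cases, the unit corresponds to $(0,1)$ and the pairing to the second projection.
\end{proof}

\subsection{The converse}

Next, we show that the summand $K_*(C^*(G))$ is forced. This is an integral counterpart of the obstruction of Ma and Wu \cite{MW}, who use an invariant measure and $KK$-theory with real coefficients.

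\begin{proposition}\label{prop:split}
Let $X$ be any $G$-space and $A=C(X)\rtimes G$. If some homomorphism $K_0(A)\to\Z$ sends $[1]$ to $1$, then the inclusion $\iota\colon C^*(G)\to A$ is split injective on $K$-theory.
\end{proposition}

\begin{proof}
By the UCT \cite{Tu}, the homomorphism is induced by some $\kappa\in KK(A,\C)$. For a separable $G$-C*-algebra $B$, compose the dual coaction
\[
B\rtimes G\to C^*(G)\otimes(B\rtimes G),\qquad bu_g\mapsto u_g\otimes bu_g,
\]
with $(\kappa\circ\iota)\otimes\operatorname{id}$. This gives an endomorphism $\theta_B$ of $K_*(B\rtimes G)$ that is natural on $KK^G$ and compatible with suspensions. So the algebras $B$ for which $\theta_B$ is bijective form a localising subcategory.

If $B=C_0(G)\otimes D$, then $D$ is a full corner of $B\rtimes G$ on which the coaction is $d\mapsto1\otimes d$. Thus $\theta_B$ is the identity. As $G$ is torsion-free and amenable, these algebras generate $KK^G$ as a localising subcategory \cite{HK,MN}. Hence $\theta_\C$ is bijective.

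Finally, let $\Delta\colon A\to A\otimes C^*(G)$ be given by $fu_g\mapsto fu_g\otimes u_g$. Then $\theta_\C=(\kappa\otimes\operatorname{id})_*\circ\Delta_*\circ\iota_*$, so $\iota_*$ has a left inverse.
\end{proof}

\begin{theorem}\label{thm:range}
Let $G$ be a countable torsion-free amenable group containing $\Z^3$, and let $A$ be a unital stably finite classifiable C*-algebra. Consider the following conditions.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a split injective graded homomorphism $K_*(C^*(G))\to K_*(A)$ which sends $[1]$ to $[1]$ and $\widetilde K_0(C^*(G))$ into the kernel of every trace.
\item $A\cong C(X)\rtimes G$ for a free minimal action on a curve.
\item $A\cong C(X)\rtimes G$ for a free minimal action on a compact metrizable space.
\end{enumerate}
Then \textup{(1)}$\Rightarrow$\textup{(2)}$\Rightarrow$\textup{(3)}. If $[1]$ generates a direct summand of $K_0(A)$, then all three are equivalent.
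\end{theorem}

\begin{proof}
Given (1), we can write $K_0(A)=D_0\oplus\widetilde K_0(C^*(G))$ with $[1]\in D_0$, and $K_1(A)=D_1\oplus K_1(C^*(G))$. Theorem~\ref{thm:realise} and classification then give (2), which implies (3). The last claim follows from Proposition~\ref{prop:split}, because every $\tau_\mu$ restricts to the canonical trace of $C^*(G)$.
\end{proof}

\begin{example}
Let $d\geq3$ and $m=2^{d-1}$, and suppose $[1]$ generates a direct summand of $K_0(A)$. Then $A$ is the crossed product of a free minimal $\Z^d$-action if and only if $\Z^m$ is a direct summand of $K_1(A)$ and $K_0(A)=D_0\oplus\Z^{m-1}$, where $[1]\in D_0$ and all traces vanish on $\Z^{m-1}$.
\end{example}

\subsection{The Jiang--Su algebra}

We now drop our standing assumptions on $G$.

\begin{theorem}\label{thm:Z}
For a countable discrete group $G$, the following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
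\item $\cZ\cong C(X)\rtimes_{\mathrm r}G$ for some action on a compact Hausdorff space.
\item $G$ is nontrivial and amenable, $K_0(C^*(G))=\Z[1]$, and $K_1(C^*(G))=0$.
\item Every unital stably finite classifiable C*-algebra $A$ for which $K_0(A)/\Z[1]$ is free is the reduced crossed product of a free minimal action of $G$ on a curve.
\end{enumerate}
If $G$ contains $\Z^3$ or is elementary amenable, then they are also equivalent to:
\begin{enumerate}[label=\textup{(\arabic*)},start=4]
\item Every unital stably finite classifiable C*-algebra is the reduced crossed product of a free minimal action of $G$ on a curve.
\end{enumerate}
\end{theorem}

\begin{example}
Every nontrivial countable torsion-free amenable group with the integral homology of a point satisfies Condition~(2), by the spectral sequence. For instance, McLain's group of finitely supported upper unitriangular rational matrices indexed by $\Q$ is locally nilpotent and acyclic \cite{Ber}. It therefore satisfies Condition~(4).
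\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Assume (1). Then $X$ is metrizable and $G$ is nontrivial. By \cite[Theorem C]{MW}, $G$ is amenable and torsion-free. Proposition~\ref{prop:split} now gives (2).

Assume (2). A subgroup of finite order $n$ yields a projection of trace $1/n$ in $C^*(G)$, so $G$ is torsion-free. Theorem~\ref{thm:realise} and classification give (3), and they give (4) if $G$ contains $\Z^3$. Each of (3) and (4) implies (1).

It remains to show that an elementary amenable group $G$ satisfying (2) contains $\Z^3$. By the Baum--Connes isomorphism, $BG$ has trivial reduced $K$-homology, and hence trivial reduced representable $K$-theory. As $H^1(G;\Z)$ and $H^2(G;\Z)$ are detected in $K$-theory, they vanish. So $\Hom(G^{\mathrm{ab}},\Z)=0=\operatorname{Ext}(G^{\mathrm{ab}},\Z)$, which forces $G^{\mathrm{ab}}=0$. It thus suffices to prove that torsion-free elementary amenable groups without $\Z^3$ are solvable, with a uniform bound on the derived length.

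Elementary amenable groups are built by directed unions and by extensions with finite or abelian quotient \cite{Cho}. By induction, we need only consider a virtually solvable torsion-free group $H$ without $\Z^3$. Let $H_0$ be a solvable normal subgroup of finite index, and let $R$ be the largest locally nilpotent normal subgroup of $H_0$. As $R$ contains its centraliser in $H_0$, the centre of $C_H(R)$ has finite index in $C_H(R)$. Being torsion-free, $C_H(R)$ is abelian by Schur's theorem.

Since $R$ does not contain $\Z^3$, its rational Lie algebra is abelian of dimension at most two or is the Heisenberg algebra. So $H/C_H(R)$ has an abelian normal subgroup whose quotient is a virtually solvable subgroup of $GL_2(\Q)$. Such a subgroup is metabelian modulo scalars, because virtually solvable subgroups of $PGL_2(\R)$ are metabelian. Hence $H$ has derived length at most $5$.
\end{proof}

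\begin{remark}
We do not know whether Conditions~(2) and~(4) of Theorem~\ref{thm:Z} are equivalent for all countable groups; the subgroup $\Z^3$ enters only through Lemma~\ref{lem:module}. Our results also do not describe the full range when $G$ has torsion or when $[1]$ does not generate a direct summand. In the latter case, odometers show that $K_*(C^*(G))$ need not be a direct summand.
\end{remark}

\begin{thebibliography}{BPRRW17}

\bibitem[AK70]{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem[Ber90]{Ber} A.~J. Berrick, \emph{Remarks on the structure of acyclic groups}, Bull. London Math. Soc. 22 (1990).

\bibitem[Bro82]{Bro} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[BPRRW17]{BPRRW} N.~Brownlowe, D.~Pask, J.~Ramagge, D.~Robertson, and M.~F. Whittaker, \emph{Zappa--Sz\'ep product groupoids and C*-blends}, Semigroup Forum 94 (2017).

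\bibitem[CGSTW23]{CGSTW} J.~R. Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear C*-algebras}, arXiv:2307.06480.

\bibitem[Cho80]{Cho} C.~Chou, \emph{Elementary amenable groups}, Illinois J. Math. 24 (1980).

\bibitem[CHS26]{CHS} J.~Curda, S.~Hua, and R.~Slutsky, \emph{C*-algebras constructed using acyclic groups}, arXiv:2611.21817.

\bibitem[DPS18]{DPS18} R.~J. Deeley, I.~F. Putnam, and K.~R. Strung, \emph{Constructing minimal homeomorphisms on point-like spaces and a dynamical presentation of the Jiang--Su algebra}, J. Reine Angew. Math. 742 (2018).

\bibitem[DPS23]{DPS23} R.~J. Deeley, I.~F. Putnam, and K.~R. Strung, \emph{Minimal homeomorphisms and topological $K$-theory}, Groups Geom. Dyn. 17 (2023).

\bibitem[Dow91]{Dow} T.~Downarowicz, \emph{The Choquet simplex of invariant measures for minimal flows}, Israel J. Math. 74 (1991).

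\bibitem[DL24]{DL} A.~Duwenig and B.~Li, \emph{The Zappa--Sz\'ep product of twisted groupoids}, arXiv:2406.00466.

\bibitem[ES26]{ES} S.~Evington and P.~Sibbel, \emph{Every classifiable simple C*-algebra has a C*-diagonal}, arXiv:2611.04648.

\bibitem[Exe87]{Exe87} R.~Exel, \emph{Rotation numbers for automorphisms of C*-algebras}, Pacific J. Math. 127 (1987).

\bibitem[Exe12]{Exe13} R.~Exel, \emph{Blends and alloys}, arXiv:1204.0486.

\bibitem[FH18]{FH} B.~Frej and D.~Huczek, \emph{Faces of simplices of invariant measures for actions of amenable groups}, Monatsh. Math. 185 (2018).

\bibitem[FT17]{FT} J.~Frisch and O.~Tamuz, \emph{Symbolic dynamics on amenable groups: the entropy of generic shifts}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem[GPS95]{GPS} T.~Giordano, I.~F. Putnam, and C.~F. Skau, \emph{Topological orbit equivalence and C*-crossed products}, J. Reine Angew. Math. 469 (1995).

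\bibitem[GL26]{GL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem[GW79]{GW} S.~Glasner and B.~Weiss, \emph{On the construction of minimal skew products}, Israel J. Math. 34 (1979).

\bibitem[HK01]{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem[IR26]{IR} N.~A. Ivanov and A.~I. Raad, \emph{Every classifiable stably finite C*-algebra has an untwisted \'etale groupoid model}, arXiv:2611.16079.

\bibitem[Kas88]{Kas} G.~G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem[KN21]{KN} D.~Kerr and P.~Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.

\bibitem[KS20]{KS} D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).

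\bibitem[LL71]{LL} A.~J. Lazar and J.~Lindenstrauss, \emph{Banach spaces whose duals are $L_1$ spaces and their representing matrices}, Acta Math. 126 (1971).

\bibitem[Li20]{Li} X.~Li, \emph{Every classifiable simple C*-algebra has a Cartan subalgebra}, Invent. Math. 219 (2020).

\bibitem[MW24]{MW} X.~Ma and J.~Wu, \emph{Almost elementary groupoid models for C*-algebras}, arXiv:2407.05251.

\bibitem[McD89]{McD} C.~McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, London Math. Soc. Lecture Note Ser. 141, 1989.

\bibitem[MN06]{MN} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem[OW87]{OW} D.~S. Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987).

\bibitem[Ren08]{Ren} J.~Renault, \emph{Cartan subalgebras in C*-algebras}, Irish Math. Soc. Bull. 61 (2008).

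\bibitem[STW25]{STW} C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Nuclear C*-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[Tu99]{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999).

\end{thebibliography}

\end{document}
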